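# Thue inequalities: the Mueller–Schmidt conjectures and a uniform version of Mahler's theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $F$ be an irreducible integral binary form of degree $r\ge3$ with at most $s+1$ nonzero coefficients, and let $A_F$ be the area of the region $|F|\le1$. We prove that $|F(x,y)|\le h$ has $A_Fh^{2/r}+O(sh^{1/r})$ integer solutions, of which $O(s+h^{2/r})$ are primitive. The implied constants are absolute, and both estimates are best possible. This proves, in a stronger form, the conjecture of Mueller and Schmidt that the number of solutions is $O(sh^{2/r})$. We also prove their conjecture on forms of large height for $r\ge2s$, and show that its conclusion fails whenever $s<r<2s$.

## 1. Introduction

Throughout, $F\in\mathbb Z[X,Y]$ is a binary form of degree $r\ge3$ and discriminant $\Delta\ne0$. For real $h\ge1$, let $N_F(h)$ be the number of $(x,y)\in\mathbb Z^2$ with
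$$0<|F(x,y)|\le h,$$
and let $P_F(h)$ be the number of these with $\gcd(x,y)=1$. Let $A_F$ be the area of $\{v\in\mathbb R^2:|F(v)|\le1\}$. Bean [Bea] proved that
$$A_F\le 3B(\tfrac13,\tfrac13)\,|\Delta|^{-1/(r(r-1))}<16\,|\Delta|^{-1/(r(r-1))}.\tag{1}$$
Implied constants are absolute unless stated otherwise. For a positive integer $h$, we write $\nu(h)$ for its number of distinct prime factors.

### Previous results

In this subsection $F$ is irreducible. Mahler [Ma] proved that
$$N_F(h)=A_Fh^{2/r}+O_F(h^{1/(r-1)}).$$
Thunder proved that $N_F(h)\ll_r h^{2/r}$ [T2]. Error terms independent of the coefficients are known in special cases, for instance in odd degree [T3], with constants depending on $r$. Bombieri and Schmidt [BS] showed that $|F(x,y)|=h$ has $O(r^{1+\nu(h)})$ primitive solutions.

Siegel suggested in 1929 that the number of solutions should be controlled by the number of coefficients. Suppose that $F$ has $s+1$ nonzero coefficients. Schmidt [Sc] and Mueller and Schmidt [MS] proved, respectively,
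$$N_F(h)\ll\sqrt{rs}\;h^{2/r}(1+\log h^{1/r}),\qquad N_F(h)\ll s^2h^{2/r}(1+\log h^{1/r}).$$
Mueller and Schmidt made two conjectures in [MS], which we state as they are recorded in [AB] and [Ben]. Here $H$ is the largest absolute value of a coefficient of $F$.

**Conjecture I.** $N_F(h)\ll s\,h^{2/r}$.

**Conjecture II.** If $\rho>0$ and $h\le H^{1-s/r-\rho}$, then $P_F(h)\le c(s,\rho)$.

Thunder [T1] reduced the logarithm in Schmidt's bound to an iterated logarithm. Akhtari and Bengoechea [AB] proved $P_F(h)\ll s$ when $r\ge s^2$ and $h$ is small in terms of $\Delta$. Bengoechea [Ben] proved Conjecture I when $|\Delta|>(r(r-1))^{8r(r-1)}$. To my knowledge, Conjecture I has remained open even for $h=1$. For diagonalizable forms $(\alpha X+\beta Y)^r-(\gamma X+\delta Y)^r$, Akhtari, Saradha and Sharma [ASS] obtained small explicit bounds when $|\Delta|$ is large in terms of $r$ and $h$.

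### New results

For $1\le s\le r$, call $F$ **$s$-sparse** if there are linearly independent *real* linear forms $\xi,\eta$ such that
$$F=\sum_{k=0}^r a_k\xi^k\eta^{r-k}\quad\text{with at most $s+1$ nonzero }a_k\in\mathbb R.\tag{2}$$
A form with at most $s+1$ nonzero coefficients is $s$-sparse. Every form is $r$-sparse. The diagonalizable forms of [ASS] with $D>0$ are $1$-sparse.

**Theorem 1.** *If $F$ is $s$-sparse and has no linear factor over $\mathbb Q$, then*
$$N_F(h)=A_Fh^{2/r}+O(s\,h^{1/r}).$$

**Theorem 2.** *If $F$ is $s$-sparse, then*
$$P_F(h)\ll s+h^{2/r},\qquad N_F(h)\ll s\,h^{1/r}+h^{2/r}.$$
*In particular, Conjecture I is true. If moreover $h\le|\Delta|^{(1-\varepsilon)/(2r-2)}$ with $0<\varepsilon\le1$, then $P_F(h)\ll s+\varepsilon^{-2}$.*

**Corollary 3.** *If $F$ is $s$-sparse and $h$ is a positive integer, then $|F(x,y)|=h$ has $O(s\,r^{\nu(h)})$ primitive solutions.*

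**Theorem 4.** *(a) Let $F$ be irreducible with at most $s+1$ nonzero coefficients, and let $r\ge2s$. If $\rho>0$ and $h\le H^{1-s/r-\rho}$, then $P_F(h)\ll s+e^{O(1/\rho)}$.*

*(b) If $s<r<2s$ and $\rho=1/(5rs)$, then $P_F(H^{1-s/r-\rho})$ is unbounded as $F$ ranges over the irreducible forms of degree $r$ with $s+1$ nonzero coefficients.*

Theorem 1 and the first two bounds of Theorem 2 are best possible for all $r,s,h$. Indeed, for a prime $p$ consider
$$F=Y^r+pX^{r-s+1}\prod_{j=1}^{s-1}(X-jY).$$
This form has $s+1$ terms, is irreducible by Eisenstein's criterion, and satisfies $F(j,1)=1$ for $0\le j<s$. So $P_F(h)\ge2s$ and $N_F(h)\ge sh^{1/r}$. Since $p\mid\Delta$, (1) gives $A_F\to0$ as $p\to\infty$. The form $X^r+2Y^r$ shows that the term $h^{2/r}$ is needed.

Our constants are effective, but we do not compute them. Explicit bounds such as those of [ASS] are therefore not superseded.

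### Method

As in [Sc] and [MS], Descartes' rule cuts the plane into $O(s)$ sectors in which $|F|$ is monotone along a circle. We cover the region $0<|F|\le1$ by rectangles on which $|F|^{1/r}$ is bounded. Solutions in rectangles of large area are counted by area.

For the other rectangles, the main new point is a dichotomy according to the proportion of the roots of $F$ that lie close to the direction of the rectangle. If this proportion is at most about $s^{-1/6}$, a strong gap principle leaves few solutions in each sector. If it is larger, the discriminant limits how tightly these roots can cluster. We then count over all sectors at once by averaging over the roots.

Apart from (1) and textbook facts, the proofs are self-contained.

## 2. Rectangles and clusters of roots

A *norm* will mean a Euclidean norm on $\mathbb R^2$ whose unit disc has area $\pi$. Its orthonormal bases have determinant $\pm1$. Fix a norm, let $\mathbb S$ be its unit circle, and for $\theta\in\mathbb S$ let $\theta,\theta^\perp$ be an orthonormal basis. For a complex linear form $\ell$ put $\|\ell\|^2=|\ell(\theta)|^2+|\ell(\theta^\perp)|^2$. This does not depend on $\theta$. Write
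$$F=e^{r\mu}\ell_1\cdots\ell_r,\qquad\|\ell_i\|=1,\quad\mu\in\mathbb R,$$
and put $\Phi=|F|^{1/r}$. For $\theta,\theta'\in\mathbb S$ we have
$$|\det(\ell_i,\ell_j)|\le\min\{1,\ |\ell_i(\theta)|+|\ell_j(\theta)|\},\qquad|\det(\theta,\theta')|\le|\ell_i(\theta)|+|\ell_i(\theta')|.\tag{3}$$
For the first inequality, compute in the basis $\theta,\theta^\perp$. For the second, take norms in the identity $\det(\theta,\theta')\ell_i=\ell_i(\theta)\det(\cdot,\theta')+\ell_i(\theta')\det(\theta,\cdot)$.

For $\theta\in\mathbb S$ and $t\ge0$ define
$$g_\theta(t)=\frac1r\#\{i:|\ell_i(\theta)|<e^{-t}\},$$
$$U_\theta(t)=\int_0^tg_\theta=-\frac1r\sum_i\log\max\{|\ell_i(\theta)|,e^{-t}\},\qquad u_\theta(t)=\mu+\frac t2-U_\theta(t),$$
$$B_\theta(t)=e^{U_\theta(t)-\mu}\,\{a\theta+b\theta^\perp:|a|\le1,\ |b|\le e^{-t}\}.$$
The function $g_\theta$ is nonincreasing. So $U_\theta$ is concave, nondecreasing and $1$-Lipschitz, and $u_\theta$ is convex. The rectangle $B_\theta(t)$ has area $4e^{-2u_\theta(t)}$.

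**Lemma 1.**

*(a) $\Phi\le2$ on $B_\theta(t)$.*

*(b) If $|\det(\theta,\theta')|\le Ke^{-t}$ with $K\ge1$, then $|U_\theta(t)-U_{\theta'}(t)|\le\log(K+1)$ and $B_\theta(t)\subset(K+1)^2B_{\theta'}(t)$.*

*(c) If $I\subset\mathbb S$ is a closed arc of length $e^{-t}\le 1$ with endpoint $\theta$, then $\max_I\log\Phi=\mu-U_\theta(t)+O(1)$.*

*Proof.* Parts (a) and (b) follow from
$$|\ell_i(a\theta+b\theta^\perp)|\le|a||\ell_i(\theta)|+|b|,\qquad|\det(\theta',a\theta+b\theta^\perp)|\le|a||\det(\theta',\theta)|+|b|.$$
The upper bound in (c) follows from (a).

For the lower bound, it suffices to show that the mean of $\log|\ell_i|$ over $I$ is at least $\log\max\{|\ell_i(\theta)|,e^{-t}\}-O(1)$. If $|\ell_i(\theta)|\ge2e^{-t}$, then $|\ell_i|\ge|\ell_i(\theta)|/2$ on $I$. Otherwise, let $\theta_0$ minimize $|\ell_i|$ on $I$. By (3), $|\ell_i(\theta')|\ge\frac12|\det(\theta',\theta_0)|$ for $\theta'\in I$. The logarithm of the right side has mean $-t+O(1)$. ∎

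**Lemma 2.** *We have $|\Delta|\le e^{2r(r-1)\mu}$, so $\mu\ge0$. If $g_\theta(t)>1/r$, then*
$$t\le4(\mu+1)\,g_\theta(t)^{-2}.$$

*Proof.* We have
$$1\le|\Delta|=e^{2r(r-1)\mu}\prod_{i\ne j}|\det(\ell_i,\ell_j)|.$$
Together with (3), this gives the first claim. If $n=rg_\theta(t)\ge2$, it also gives $n(n-1)(t-\log2)\le2r^2\mu$. Now use $n(n-1)\ge n^2/2$. ∎

## 3. Consequences of sparsity

Fix a representation (2), scaled so that $\det(\xi,\eta)=\pm1$. We begin with a classical count of zeros in a sector.

**Lemma 3.** *A nonzero polynomial $f$ of degree at most $r$ with at most $s+1$ terms has at most $s+r\varphi/\pi$ nonzero roots with $|\arg z|\le\varphi$, for $0<\varphi<\pi$.*

*Proof.* Dividing by a monomial, assume $f(0)=1$. By a limiting argument, assume that there are no roots on the rays $\arg z=\pm\varphi$. On each ray, $\operatorname{Im}f$ is a real polynomial in $|z|$ with at most $s$ terms. It either vanishes identically or has at most $s-1$ positive zeros. So $\arg f$ changes by at most $s\pi$ along each ray. Along a large circular arc joining the rays, it changes by at most $2r\varphi+o(1)$. Apply the argument principle. ∎

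Call a norm *diagonal* if its square is $c^2\xi^2+c^{-2}\eta^2$. When using such a norm, we rescale $\xi,\eta$ so that $c=1$. The lines $\xi\eta=0$ and $\xi=\pm\eta$ then cut $\mathbb S$ into eight closed *octants*. Put
$$\Psi=\max_k|a_k\xi^k\eta^{r-k}|^{1/r},\qquad\sigma(\theta)=\min\{|\xi(\theta)|,|\eta(\theta)|\},\qquad\tau(\theta)=\log\frac{10}{\sigma(\theta)}\in(0,\infty].$$

**Lemma 4.** *Suppose that the norm is diagonal.*

*(a) If $\tau(\theta)\le t\le t'$, then $U_\theta(t')-U_\theta(t)\le\frac sr(t'-t)+1$.*

*(b) Let $0\le t\le\tau(\theta)$. Fix an octant containing $\theta$, and let $\theta_0$ be its endpoint on $\xi\eta=0$. Then $U_\theta(t)=U_{\theta_0}(t)+O(1)$. If $\theta'$ lies in this octant and $\sigma(\theta')\asymp e^{-t}$, then*
$$\mu-U_\theta(t)=\log\Psi(\theta')+O(1).$$

*Proof.* By symmetry we work in the octant $0\le\xi\le\eta$. Write $\ell_i=\alpha_i\xi+\beta_i\eta$, where $|\alpha_i|^2+|\beta_i|^2=1$.

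(a) Put $\sigma=\sigma(\theta)$ and $z_0=\xi(\theta)/\eta(\theta)\in[\sigma,1]$. Suppose $|\ell_i(\theta)|<e^{-t}\le\sigma/10$. Then $|\alpha_iz_0+\beta_i|<\sqrt2e^{-t}\le1/10$, which forces $|\alpha_i|\ge1/2$. So the root $-\beta_i/\alpha_i$ of $\sum a_kz^k$ lies within $3e^{-t}$ of $z_0$. It is nonzero, and its argument has absolute value at most $5e^{-t}/\sigma$. Lemma 3 gives
$$g_\theta(t)\le s/r+2e^{-t}/\sigma\qquad(t\ge\tau(\theta)).$$
Integrating proves (a).

(b) The first claim follows from Lemma 1(b), since $|\det(\theta,\theta_0)|=\sigma(\theta)\le10e^{-t}$. The polynomial $\sum a_ke^{-kt}z^k$ has Mahler measure $e^{r\mu}\prod_i\max\{|\alpha_i|e^{-t},|\beta_i|\}$. The $i$th factor is within a factor $\sqrt2$ of $\max\{e^{-t},|\ell_i(\theta_0)|\}$. The Mahler measure is within a factor $2^r$ of the largest absolute value of a coefficient. Taking $r$th roots gives
$$e^{\mu-U_{\theta_0}(t)}\asymp\max_k|a_ke^{-kt}|^{1/r}\asymp\Psi(\theta').\qquad∎$$

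### Choice of the norm

If $r<2s$, choose a norm for which $\mu$ is within $1$ of its infimum over all norms. If $r\ge2s$, choose a diagonal norm for which $\mu$ is within $1$ of its infimum over diagonal norms. The norm is fixed from now on. Minimizing a height over real changes of variables is a classical device; compare [T3].

**Lemma 5.** *There is an absolute constant $C_1$ such that, for all $\theta$ and $0\le t\le t'$,*
$$u_\theta(t)\ge\mu-C_1,\qquad u_\theta(t')\ge u_\theta(t)-C_1,\qquad t\ll1+\max\{u_\theta(t),0\}.$$

*Proof.* For the norm with orthonormal basis $e^{t/2}\theta,\ e^{-t/2}\theta^\perp$, the quantity corresponding to $\mu$ is
$$\mu+\frac1{2r}\sum_i\log\big(e^t|\ell_i(\theta)|^2+e^{-t}|\ell_i(\theta^\perp)|^2\big)\le u_\theta(t)+\tfrac12\log2.$$
This proves the first inequality if $r<2s$. If $r\ge2s$, it proves it for $\theta$ on $\xi\eta=0$. Lemma 4(b) extends it to all $\theta$ and $t\le\tau(\theta)$. Since $s/r\le1/2$, Lemma 4(a) extends it to $t\ge\tau(\theta)$.

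If $u_\theta(t)\le\mu$, the second inequality follows from the first. If $u_\theta(t)>\mu=u_\theta(0)$, it follows from convexity.

Finally, put $t_0=36(\mu+1)$. By Lemma 2, $g_\theta\le1/3$ beyond $t_0$. So $u_\theta(t)\ge-C_1+(t-t_0)/6$ for $t\ge t_0$. As $\mu\le u_\theta(t)+C_1$, the third inequality follows. ∎

### Sectors and cells

Let $Q=\|\cdot\|^2$. The critical points of $F$ on $\mathbb S$ are the zeros of $F_\xi Q_\eta-F_\eta Q_\xi$, a form with at most $3(s+1)$ terms in $\xi,\eta$. This form is nonzero, since otherwise $F$ would be a multiple of $Q^{r/2}$, contradicting $\Delta\ne0$. By Descartes' rule, $F$ has $O(s)$ zeros and critical points on $\mathbb S$.

Cut $\mathbb S$ at these points, and at $O(1)$ further points so that all arcs have length at most $1$. If $r\ge2s$, also cut at the ends of the octants and wherever the index attaining the maximum in $\Psi$ changes. This adds $O(s)$ cuts, since in each quadrant we are comparing at most $s+1$ affine functions of $\log|\xi/\eta|$.

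We call the resulting $O(s)$ closed arcs **sectors**. On each sector $S$, the function $\Phi$ is strictly monotone. Let $\theta_S$ be the endpoint where it is smallest.

Let $D$ be a large absolute constant. For $n\ge0$ put
$$I_n=\{\theta\in S:\Phi(\theta)\le e^{-nD}\max\nolimits_S\Phi\},\qquad t_n=-\log|I_n|,$$
keeping only those $n$ for which the length $|I_n|$ is positive. Lemma 1(c) gives $U_{\theta_S}(t_{n+1})-U_{\theta_S}(t_n)=D+O(1)$. So we can fix $D$ such that
$$t_{n+1}-t_n\ge U_{\theta_S}(t_{n+1})-U_{\theta_S}(t_n)\ge1.\tag{4}$$

The **cells** of $S$ are the arcs $I_n\setminus I_{n+1}$, together with the last $I_n$ if there is one. Assign each endpoint shared by two cells to just one of them. Then the cells of all the sectors partition $\{\theta\in\mathbb S:F(\theta)\ne0\}$.

For the cell $c$ arising from $I_n\subset S$, put
$$\theta_c=\theta_S,\qquad t_c=t_n,\qquad B_c=B_{\theta_c}(t_c),\qquad R_c=\{a\theta:\theta\in c,\ 0<a\le1/\Phi(\theta)\}.$$
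By (4) and Lemma 1(c),
$$\tfrac12e^{-t_c}\le|c|\le e^{-t_c},\qquad\log\Phi=\mu-U_{\theta_c}(t_c)+O(1)\ \text{ on }c.\tag{5}$$
The regions $R_c$ partition $\{0<\Phi\le1\}$. By (5), there is an absolute constant $C_2\ge1$ such that
$$R_c\subset C_2B_c,\qquad\operatorname{area}R_c\asymp\operatorname{area}B_c,\qquad\sum_c\operatorname{area}R_c=A_F.\tag{6}$$

## 4. Very good rational approximations

We need a quantitative form of Thue's theorem. The argument is Thue's [Th]. We include it to make the uniformity in the degree explicit.

**Lemma 6.** *There is an absolute constant $C_3$ with the following property. Let $\Lambda\ge r\ge3$. Let $\alpha$, with $|\alpha|\le1$, be a root of a nonzero integer polynomial of degree at most $r$ and height at most $e^\Lambda$. Then there are $O(1)$ reduced fractions $p/q$ with*
$$0<|\alpha-p/q|\le q^{-0.95r},\qquad\log q\ge C_3r\Lambda.$$

*Proof.* The primitive minimal polynomial $f$ of $\alpha$ has degree $d\le r$ and height $e^{O(\Lambda)}$. If $d\le2$, Liouville's inequality $|\alpha-p/q|\ge e^{-O(\Lambda)}q^{-2}$ leaves no solutions. So let $d\ge3$.

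Take distinct solutions $x_1=p_1/q_1$ and $x_2=p_2/q_2$ with $q_1\le q_2$. From $1/(q_1q_2)\le2q_1^{-2.85}$ we get $q_2\ge q_1^{3/2}$. It therefore suffices to prove that $m=\lceil\log q_2/\log q_1\rceil$ is less than $100$.

Suppose $m\ge100$, and put $n=\lfloor0.51dm\rfloor$. If $C_3$ is large, every factor $e^{O(n\Lambda)}$ below is at most $q_1^{m/100}$.

We seek $G_1,G_2\in\mathbb Z[X]$ of degree at most $n$ such that $G_1-\alpha G_2$ vanishes to order at least $m$ at $\alpha$. Express its divided derivatives at $\alpha$ in the basis $1,\alpha,\dots,\alpha^{d-1}$ and clear denominators. This gives $dm$ linear equations, with integer coefficients of size $e^{O(n\Lambda)}$, in $2(n+1)>1.02dm$ unknowns. Siegel's lemma gives a nonzero solution of height $e^{O(n\Lambda)}$.

The Wronskian $V=G_1'G_2-G_1G_2'$ is nonzero. Otherwise $G_1-\alpha G_2$ would be a nonzero constant times a nonzero rational polynomial. That polynomial would be divisible by $f^m$, although $n<dm$.

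If $V$ vanishes to order $k$ at $x_1$, then $q_1^k$ divides its leading coefficient, so $k\le m/100$. Put $G=G_1-x_2G_2$. Since $V=G'G_2-GG_2'$, we have $G^{(j)}(x_1)\ne0$ for some $j\le k+1\le m/50$. Writing $G=(G_1-\alpha G_2)+(\alpha-x_2)G_2$, we obtain
$$q_1^{-n-m}\le q_1^{-n}q_2^{-1}\le\frac{|G^{(j)}(x_1)|}{j!}\le e^{O(n\Lambda)}\max\{|\alpha-x_1|^{m-j},|\alpha-x_2|\}\le q_1^{\,0.01m-0.95\cdot0.98\,dm}.$$
Hence $0.931d\le0.51d+1.01$, which is false for $d\ge3$. ∎

## 5. Lattice points along one direction

Call $v\in\mathbb Z^2$ **admissible** if it is primitive and $F(v)\ne0$. Then $\Phi(v)\ge1$.

In this section and the next, $T\ge1$ and $W\ge C_0$ are parameters. Here $C_0\ge7$ is an absolute constant, fixed in the proof of Lemma 9. Put
$$L=\log3T,\qquad w_\theta(t)=u_\theta(t)-L,\qquad\omega=2+\frac{\mu+L}W,$$
$$\kappa=\min\{\tfrac13,s^{-1/6}\},\qquad\kappa_0=\min\{\tfrac13,r^{-1/2}\}.$$
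Note that $1/r\le\kappa_0\le\kappa$. When $\theta$ is fixed, we drop it from the notation.

**Lemma 7.** *Let $t\le t'$, and let $v\in TB(t)$ and $v'\in TB(t')$ be admissible.*

*(a) If $v'\ne\pm v$, then $U(t')-U(t)\ge2w(t)$.*

*(b) If $v'=\pm v$, then $U(t')-U(t)\ll L$.*

*Proof.* (a) This follows from
$$1\le|\det(v,v')|\le2T^2e^{U(t)+U(t')-2\mu-t}=2T^2e^{U(t')-U(t)-2u(t)}.$$

(b) Write $U(t')-U(t)=2\delta$, and choose $t''\in[t,t']$ with $U(t'')=U(t)+\delta$. The length of $B(t)$ in the direction $\theta$ is $e^{-\delta}$ times that of $B(t'')$. The length of $B(t')$ is $e^\delta$ times that of $B(t'')$, and Lemma 5 gives $\operatorname{area}B(t')\ll\operatorname{area}B(t'')$. So the width of $B(t')$ is $O(e^{-\delta})$ times that of $B(t'')$.

Since $v$ lies in both $TB(t)$ and $TB(t')$, it lies in $O(Te^{-\delta})B(t'')$. Lemma 1(a) gives $1\le\Phi(v)\ll Te^{-\delta}$. ∎

A **chain** in the direction $\theta$ consists of numbers $0\le t_1\le\dots\le t_n$ and pairwise linearly independent admissible vectors $v_j\in TB(t_j)$, with $w_j:=w(t_j)\ge W$ for all $j$. By Lemma 7(a),
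$$U(t_{j+1})-U(t_j)\ge2w_j\ge2C_0.\tag{7}$$
For $1\le j<n$ define the slopes
$$\gamma_j=\frac{U(t_{j+1})-U(t_j)}{t_{j+1}-t_j}.$$
They are positive and nonincreasing in $j$, and $\gamma_j\le g(t_j)$. If $\gamma_j\le1/3$, then (7) gives
$$w_{j+1}=w_j+\Big(\frac1{2\gamma_j}-1\Big)\big(U(t_{j+1})-U(t_j)\big)\ge(\gamma_j^{-1}-1)w_j\ge\gamma_j^{-1/2}w_j.\tag{8}$$
We also have
$$(\mu+L)/\omega\le w_j\le\mu+t_j/2.\tag{9}$$

**Lemma 8.** *In any chain:*

*(a) if $\kappa_0<\gamma\le1/3$, the number of $j$ with $\gamma^2<\gamma_j\le\gamma$ is $O\big(1+\log\omega/\log(1/\gamma)\big)$;*

*(b) the number of $j$ with $\gamma_j\le\kappa_0$ is $O(1+\log\omega/\log r)$.*

*Proof.* (a) These indices are consecutive. For each of them $g(t_j)>\gamma^2>1/r$, so $t_j\ll(\mu+1)\gamma^{-4}$ by Lemma 2. By (9), the ratio of any two of the corresponding $w_j$ is $O(\omega\gamma^{-4})$. By (8), consecutive ratios are at least $\gamma^{-1/2}$. This proves (a).

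(b) These indices are also consecutive, and they satisfy $w_{j+1}\ge r^{1/4}w_j$. Put $E=r^2(\mu+L)$, and let $C$ be a large absolute constant. By (9), after discarding $O(1+\log(C\omega)/\log r)$ indices, we may assume $t_j\ge CrE$. We show that $O(1)$ indices remain. The implied constants in what follows do not depend on $C$.

Let $\ell$ be a factor $\ell_i$ with $|\ell_i(\theta)|$ minimal. Since $g(t_j)\ge\gamma_j>0$, we have $|\ell(\theta)|<e^{-t_j}$. By Lemma 2, $g(t)\le1/r$ for $t>r^2(\mu+1)$, so $U(t_j)\le t_j/r+E$. Therefore
$$\|v_j\|\le e^{t_j/r+2E},\qquad|\ell(v_j)|\le e^{-(r-1)t_j/r+2E}.$$
Also $1\le|F(v_j)|\le e^{r\mu}|\ell(v_j)|\,\|v_j\|^{r-1}$. Consequently
$$0<|\ell(v_j)|\le e^{2rE}\|v_j\|^{1-r},\qquad\log\|v_j\|\ge t_j/r-O(E)\ge(C-O(1))E.\tag{10}$$

Choose a reduced basis $b_1,b_2$ of $\mathbb Z^2$, so that $\|b_1\|\le\|b_2\|$ and $1\le\|b_1\|\|b_2\|\le2$. The integral form $G(X,Y)=F(Xb_1+Yb_2)$ has nonzero discriminant. So its coefficients of $X^r$ and $X^{r-1}Y$ are not both zero, and
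$$1\le re^{r\mu}\|b_1\|^{r-1}\|b_2\|\le2re^{r\mu}\|b_1\|^{r-2}.$$
Thus $\big|\log\|b_i\|\big|\ll\mu+1$ for $i=1,2$. It follows that $G$ has height $e^{O(r(\mu+1))}$. By Cramer's rule, it also follows that
$$\log\|pb_1+qb_2\|=\log\max\{|p|,|q|\}+O(\mu+1)\qquad\text{for real }(p,q)\ne(0,0).$$

Interchange $b_1,b_2$ if necessary so that $|\ell(b_1)|\ge|\ell(b_2)|$. As $\|\ell\|=1$, we have $|\ell(b_1)|\ge e^{-O(\mu+1)}$. The number $\alpha=-\ell(b_2)/\ell(b_1)$ is a root of $G(X,1)$, and $|\alpha|\le1$.

Write $\pm v_j=pb_1+qb_2$ with $q\ge0$, and put $M=\max\{|p|,q\}$. By (10),
$$0<|p-\alpha q|\le e^{O(rE)}M^{1-r},\qquad\log M\ge(C-O(1))E.$$
For large $C$ this gives $|p-\alpha q|\le1$, hence $q\ge M-1$, and then $0<|\alpha-p/q|\le q^{-0.95r}$. Distinct $j$ give distinct fractions. If $C$ is large enough, Lemma 6 applies with $\Lambda=O(r(\mu+1))$ and leaves $O(1)$ indices. ∎

**Lemma 9.** *Let $S$ be a sector. A chain in the direction $\theta_S$ with $e^{-t_1}\le|S|$ and $g(t_1)\le\kappa$ has length*
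$$n\ll1+\frac{\log\omega}{\log(s+2)}.$$

*Proof.* All slopes are at most $\kappa$, and $\log r\ge\log(1/\kappa)\asymp\log(s+2)$. By Lemma 8, it suffices to cover the slopes exceeding $\kappa_0$, with at most one exception, by $O(1)$ intervals $(\gamma^2,\gamma]$ with $\kappa_0<\gamma\le\kappa$.

If $r<4s^2$, then $\log(1/\kappa_0)\ll\log(1/\kappa)$. So $O(1)$ of the values $\gamma=\kappa,\kappa^2,\kappa^4,\dots$ suffice.

Now let $r\ge4s^2$, so that the norm is diagonal. Put $\tau=\tau(\theta_S)$. If $t_j\ge\tau$, then Lemma 4(a) and (7) give $\gamma_j\le2s/r\le r^{-1/2}$, and hence $\gamma_j\le\kappa_0$. At most one index satisfies $t_j<\tau<t_{j+1}$.

It remains to treat the indices with $t_{j+1}\le\tau$. By symmetry, assume that $S$ lies in the octant $0\le\xi\le\eta$. A single index $k$ attains the maximum in $\Psi$ throughout $S$. For $t_1\le t\le\tau$, the subarc of $S$ of length $e^{-t}$ starting at $\theta_S$ has an endpoint $\theta'$ with $\xi(\theta')\asymp e^{-t}$. Lemma 4(b) gives
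$$U(t)=\beta t+\mu-\tfrac1r\log|a_k|+O(1)\qquad(t_1\le t\le\tau),$$
where $\beta=k/r$. By (7), we can fix the absolute constant $C_0$ so large that $|1-\beta/\gamma_j|\le1/4$ whenever $t_{j+1}\le\tau$. These slopes then differ by factors of at most $5/3$. They all lie in $(\gamma^2,\gamma]$, where $\gamma\le1/3$ is the largest of them. ∎

## 6. The main count

Call a cell $c$ **thin** if $w_{\theta_c}(t_c)\ge W$, and **occupied** if $TB_c$ contains an admissible vector. By Lemma 7(a) with $t=t'$, a thin occupied cell has exactly one admissible pair $\pm v_c\in TB_c$.

**Proposition 10.** *There are $O(s\omega L)$ thin occupied cells. They give $O(s+\omega^2)$ distinct pairs $\pm v_c$.*

*Proof.* Call a thin occupied cell *light* if $g_{\theta_c}(t_c)\le\kappa$, and *heavy* otherwise.

**Light cells.** Fix a sector. For each pair arising from its light cells, choose one such cell. Ordered by $t_c$, any finite set of these choices forms a chain as in Lemma 9. So light cells give in total
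$$\ll s\Big(1+\frac{\log\omega}{\log(s+2)}\Big)\ll s+\omega^2$$
pairs. For the last inequality, consider separately $\omega\le s+2$ and $\omega>s+2$.

By Lemma 7(b) and (4), each pair arises from $O(L)$ cells of a given sector. Hence there are $O(s\omega L)$ light cells.

**Heavy cells.** For $1\le i\le r$, let $\mathcal C_i$ be the set of heavy cells with $|\ell_i(\theta_c)|<e^{-t_c}$. We claim that
$$\mathcal C_i\text{ gives }O(\omega\kappa^{-2})\text{ pairs, each arising from }O(L\kappa^{-1})\text{ cells of }\mathcal C_i.\tag{11}$$
Every heavy cell belongs to more than $\kappa r$ of the sets $\mathcal C_i$. So (11) and double counting show that heavy cells give
$$\ll\omega\kappa^{-3}\ll\omega s^{1/2}\le s+\omega^2$$
pairs, and that the number of heavy cells is $\ll\omega L\kappa^{-4}\ll s\omega L$. It remains to prove (11).

Let $\vartheta\in\mathbb S$ minimize $|\ell_i|$. For $c\in\mathcal C_i$, (3) gives $|\det(\theta_c,\vartheta)|\le2e^{-t_c}$. By Lemma 1(b),
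$$|U_{\theta_c}(t)-U_\vartheta(t)|\le\log3\quad(0\le t\le t_c),\qquad v_c\in9TB_\vartheta(t_c).\tag{12}$$
Since $c$ is heavy and $\kappa\ge1/r$, Lemma 2 gives
$$0\le U_\vartheta(t_c)\le t_c\le4(\mu+1)\kappa^{-2}.\tag{13}$$

Take $c,c'\in\mathcal C_i$ with $t_c\le t_{c'}$. We apply Lemma 7 in the direction $\vartheta$, with $9T$ in place of $T$. If $v_{c'}\ne\pm v_c$, it gives
$$U_\vartheta(t_{c'})-U_\vartheta(t_c)\ge2(W-\log27)\ge W.$$
By (13), there are at most $1+4(\mu+1)\kappa^{-2}/W\ll\omega\kappa^{-2}$ distinct pairs.

If $v_{c'}=\pm v_c$, then Lemma 7(b), (12) and the heaviness of $c'$ give
$$\kappa(t_{c'}-t_c)\le U_{\theta_{c'}}(t_{c'})-U_{\theta_{c'}}(t_c)\le U_\vartheta(t_{c'})-U_\vartheta(t_c)+2\log3\ll L.$$
So for a given pair, the numbers $t_c$ lie in an interval of length $O(L\kappa^{-1})$.

Finally, for any $t\ge0$, the cells of $\mathcal C_i$ with $t\le t_c\le t+1$ are disjoint arcs of length $\gg e^{-t}$, by (5). They all lie within distance $O(e^{-t})$ of $\pm\vartheta$. Hence there are $O(1)$ of them. This proves (11). ∎

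## 7. Proofs of Theorems 1 and 2 and Corollary 3

Put $Z=h^{1/r}$. In this section, given $T\ge1$, we take
$$W=\max\{C_0,\ \mu-L-C_1\}.$$
Then $\omega\ll L$. By Lemma 5, every cell satisfies $w_{\theta_c}(t_c)\ge\mu-L-C_1$. Therefore
$$u_{\theta_c}(t_c)<L+C_0\quad\text{for every cell that is not thin.}\tag{14}$$

### Proof of Theorem 2

Take $T=C_2Z$. By (6), every primitive solution lies in some $TB_c$. Thin cells contribute $O(s+\omega^2)$ solutions, by Proposition 10.

A convex body $K\subset\mathbb R^2$ symmetric about the origin contains at most $2+2\operatorname{area}K$ primitive points. Indeed, if it contains more than one pair, order the points by angle. Consecutive points span, with the origin, nonoverlapping triangles of area at least $1/2$.

If $c$ is not thin, then $\operatorname{area}(TB_c)\gg1$ by (14). So $TB_c$ contains $O(Z^2\operatorname{area}R_c)$ primitive points. Summing with (6), we obtain
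$$P_F(h)\ll s+\omega^2+A_FZ^2.\tag{15}$$
Since $\omega\ll L\ll Z$ and $A_F<16$, this gives $P_F(h)\ll s+Z^2$. Hence
$$N_F(h)=\sum_{1\le d\le Z}P_F(h/d^r)\ll\sum_{1\le d\le Z}(s+Z^2/d^2)\ll sZ+Z^2.$$

Now suppose $h\le|\Delta|^{(1-\varepsilon)/(2r-2)}$. Then $A_FZ^2<16$ by (1), and $\log Z\le(1-\varepsilon)\mu$ by Lemma 2. So $W\gg1+\varepsilon\mu$ and $\mu+L\ll1+\mu$. Thus $\omega\ll1/\varepsilon$, and (15) gives $P_F(h)\ll s+\varepsilon^{-2}$. ∎

### Proof of Theorem 1

As $F$ has no rational linear factor, every primitive vector is admissible. Let $\lambda_c$ be the least $\lambda$ such that $\lambda B_c$ contains a nonzero integer point. Lemma 1(a) gives $\lambda_c\ge1/2$.

Let $T\ge1$. By (14) and Lemma 5, a cell that is not thin has $t_c\ll L$. By (4), there are $O(sL)$ such cells. Together with Proposition 10, this gives
$$\#\{c:\lambda_c\le T\}\ll s(\log3T)^2.$$
Consequently
$$\sum_c\frac1{\lambda_c}\ll\sum_{n\ge0}e^{-n}\,\#\{c:\lambda_c\le e^n\}\ll s.\tag{16}$$
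We claim that, for every cell,
$$\big|\#(ZR_c\cap\mathbb Z^2)-Z^2\operatorname{area}R_c\big|\ll Z/\lambda_c.\tag{17}$$
Summing (17) over $c$ proves the theorem, by (6) and (16).

Suppose first that $\lambda_c>C_2Z$. Then $ZR_c$ contains no integer point. Minkowski's theorem gives $\operatorname{area}B_c\le4\lambda_c^{-2}$, so $Z^2\operatorname{area}R_c\ll(Z/\lambda_c)^2\le Z/\lambda_c$.

Suppose next that $\lambda_c\le C_2Z$. Apply the linear map taking $B_c$ to the square $[-1,1]^2$. It takes $\mathbb Z^2$ to a lattice $\Gamma$ whose nonzero vectors have standard Euclidean length at least $\lambda_c$. The image of $R_c$ is bounded by two segments of length $O(1)$ and, up to a reflection, by a curve
$$\varphi\mapsto\big(a(\varphi)\cos\varphi,\ a(\varphi)\,e^{t_c}\sin\varphi\big).$$
Here $\varphi$ runs over a subinterval of $[0,e^{-t_c}]$. The function $a$ is monotone because $\Phi$ is, and $a\asymp1$ by (5). Each coordinate is thus a product of two monotone functions of size $O(1)$. So the curve has length $O(1)$, and the image of $ZR_c$ has perimeter $O(Z)$.

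Tile the plane by the fundamental parallelograms of a reduced basis of $\Gamma$. Both altitudes of such a parallelogram are $\gg\lambda_c$. So a curve of length $O(Z)$ meets $O(1+Z/\lambda_c)=O(Z/\lambda_c)$ tiles. The left side of (17) is at most the number of tiles meeting the boundary. This proves (17). ∎

### Proof of Corollary 3

We use the reduction of Bombieri and Schmidt [BS]. It preserves $s$-sparsity, just as it preserves diagonalizability in [ASS]. By Theorem 2, the set of primitive solutions is finite.

Let $p\mid h$. Over $\overline{\mathbb Q}_p$, write $F=aL_1\cdots L_r$, where the largest $p$-adic absolute value of a coefficient of each $L_i$ is $1$. Assign to each primitive solution $v$ an index $i$ minimizing $|L_i(v)|_p$. Among the solutions with index $i$, choose $v_i$ maximizing $|L_i(v_i)|_p$. All these solutions lie in the lattice
$$\Gamma_{p,i}=\{v\in\mathbb Z^2:|L_i(v)|_p\le|L_i(v_i)|_p\}.$$
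As $v_i$ is primitive, $|\det(L_i,L_j)|_p\le\max\{|L_i(v_i)|_p,|L_j(v_i)|_p\}=|L_j(v_i)|_p$. So for all $v\in\Gamma_{p,i}$ and all $j$,
$$|L_j(v)|_p\le\max\{|L_i(v)|_p,\ |\det(L_i,L_j)|_p\}\le|L_j(v_i)|_p.$$

Intersecting over $p\mid h$, we cover the primitive solutions by at most $r^{\nu(h)}$ lattices. If $b_1,b_2$ is a basis of one of them, the last inequality shows that $G=F(Xb_1+Yb_2)/h$ has integer coefficients. The form $G$ is $s$-sparse and has nonzero discriminant. By Theorem 2, the equation $|G|=1$ has $O(s)$ solutions. ∎

## 8. Proof of Theorem 4

### Part (a)

Put $Z=h^{1/r}$ and $\chi=(\log H)/r$, so that
$$0\le\log Z\le(1-s/r-\rho)\chi.$$
Let $C_4$ be a large absolute constant. If $\rho\chi\le C_4$, then Theorem 2 gives $P_F(h)\ll s+e^{2C_4/\rho}$. So assume $\rho\chi>C_4$. In particular $\rho<1$ and $\chi>1$.

Take $\xi=X$ and $\eta=Y$ in (2). Since $r\ge2s$, the chosen norm is diagonal. Rescaling $\xi,\eta$ changes neither $\xi\eta=XY$ nor $\Psi$. Comparison with the standard norm, through the Mahler measure of $F$, gives $\mu\le\chi+O(1)$.

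At most four primitive solutions have $xy=0$. Let $v=(x,y)$ be any other, and put $a=\max\{|x|,|y|\}$ and $b=\min\{|x|,|y|\}\ge1$. Since $F$ is irreducible, its coefficients of $X^r$ and $Y^r$ are nonzero, so $\Psi(v)^r\ge a^r$. Also $\Psi(v)^r\ge Hb^r$. Using $r\ge2s$, we get
$$\Psi(v)^r\ge(Hb^r)^{1-s/r}(a^r)^{s/r}\ge H^{1-s/r}|xy|^s.\tag{18}$$

Put $\theta=v/\|v\|$ and $t^*=\log(10\|v\|^2)$. Since $|xy|\le\sigma(\theta)\|v\|^2\le\sqrt2\,|xy|$, we have
$$0\le t^*-\tau(\theta)=\log|xy|+O(1).$$
Apply Lemma 4(b) with $\theta'=\theta$ and $t=\tau(\theta)$, then Lemma 4(a), and then (18). This gives
$$u_\theta(t^*)\ge\log\Psi(v)-\frac sr\log|xy|-O(1)\ge\log Z+\rho\chi-O(1).\tag{19}$$

Let $c$ be the cell containing $\theta$. By (5) and Lemma 1(b),
$$\log Z\ge\log\Phi(v)=u_\theta(t^*)+U_\theta(t^*)-U_\theta(t_c)+O(1).$$
If $C_4$ is large, this and (19) force $t_c>t^*$. Lemmas 1(b) and 5 now give
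$$u_{\theta_c}(t_c)\ge u_\theta(t^*)-O(1)\ge\log Z+\rho\chi-O(1).$$

Take $T=C_2Z$ and $W=\rho\chi/2$. For large $C_4$ we have $W\ge C_0$, the cell $c$ is thin, and $v\in TB_c$. Since $\mu+L\ll\chi$, we have $\omega\ll1/\rho$. Proposition 10 gives $P_F(h)\ll s+\rho^{-2}$. ∎

### Part (b)

Here implied constants may depend on $r$. Let $q$ be a large even integer, and put $A=q^{2s}$ and $z_0=A+1/q$. Let $\mathcal T$ be the Taylor polynomial of $z^r$ at $z_0$ of degree $s-1$, and write
$$\mathcal T(z)=\sum_{j<s}c_j(z-A)^j.$$
Choose even integers $b_j=c_j+O(1)$ with $b_0\equiv2\pmod4$. Put
$$f(z)=z^r-\sum_{j<s}b_j(z-A)^j,\qquad F(X,Y)=Y^rf(X/Y).$$
Since $4\mid A$, the polynomial $f$ is Eisenstein at $2$. So $F$ is irreducible.

For $k<s$, the coefficient of $z^k$ in $\mathcal T$ is
$$(-1)^{s-1-k}\binom rk\binom{r-k-1}{s-1-k}z_0^{\,r-k}.$$
Replacing the $c_j$ by the $b_j$ changes it by $O(A^{s-1-k})$. So for large $q$, the form $F$ has exactly $s+1$ nonzero coefficients, and $H\asymp A^r=q^{2rs}$.

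For $|z-z_0|\le q^{-2}$, Taylor's formula gives
$$|f(z)|\ll A^{r-s}q^{-2s}+1\ll A^{r-s}q^{-2s}.$$
For each integer $m$ with $1\le m\le q^{1/(2r)}$, put $y=mq+1$ and $x=Ay+m$. Then $\gcd(x,y)=1$ and $|x/y-z_0|=1/(qy)\le q^{-2}$. Since $r\le2s-1$,
$$0<|F(x,y)|\ll m^rq^{r-2s}A^{r-s}\le q^{-1/2}A^{r-s}\asymp H^{1-s/r-1/(4rs)}.$$
Hence $P_F(H^{1-s/r-1/(5rs)})\ge\lfloor q^{1/(2r)}\rfloor$ for all large even $q$. ∎
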